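\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\Qed}{\rule{2.5mm}{3mm}}
\newenvironment{proof}{{\noindent\sc Proof.}}{\hfill$\Qed$\\}
\newcommand{\Aut}{\mathrm{Aut}\,}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Case}[1]{\smallskip\noindent{\sc Case #1.}\ }

\begin{document}

\begin{center}
{\bf\large ALMOST SPANNING CYCLES IN VERTEX-TRANSITIVE GRAPHS OF ALMOST EVERY ORDER}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We prove that there is a set $\E$ of positive integers, with at most $x^{1/2+o(1)}$ members up to $x$, such that
every connected vertex-transitive graph of order $n\notin\E$ contains a cycle of length $(1-o(1))n$.
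The set $\E$ contains no number $kp$ in which $p$ is a prime larger than $k$.
\end{abstract}

\begin{quotation}
\noindent{\em Keywords:} vertex-transitive graph, long cycle, Hamilton cycle, normal quotient, simple group.
\end{quotation}

\section{Introductory remarks}
\label{sec:intro}

Our subject is the length of a longest cycle in a connected vertex-transitive graph about which nothing is known except
its order. (The letter $p$ is reserved for primes.) Lov\'asz \cite{Lov} asked in 1969 whether such a graph must have
a Hamilton path. Two opposing conjectures followed. According to Thomassen (see \cite{Ber}), all but finitely many
connected vertex-transitive graphs have a Hamilton cycle. According to Babai \cite{Bab95}, there is an $\eps>0$ such
that, for infinitely many $n$, some connected vertex-transitive graph of order $n$ has no cycle of length at
least $(1-\eps)n$.

One line of research prescribes the arithmetic form of the order. Kutnar and \v Sparl \cite{KS} found Hamilton paths
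for order $6p$. Hamilton cycles have since been obtained, with the known exceptions, for the orders $6p$ \cite{DZ},
products of two primes \cite{DKM} and prime powers \cite{MMM}. For Cayley graphs one may add the
orders $kp$ with $k<48$ \cite{MW} and products of four distinct primes \cite{LMM}. Together these orders form a set of
density zero.

A second line of research looks for long cycles in all connected vertex-transitive graphs. Babai's bound
$\sqrt{3n}$ \cite{Bab79} was recently raised to $n^{2/3-o(1)}$ \cite{BCPS}, to $n^{1-o(1)}$ \cite{LM}, and finally, by
Ma and Zhao \cite{MZ}, to $cn$ for some absolute constant $c>0$. Ma and Zhao also obtain a cycle of length
$(1-o(1))n$ when the valency tends to infinity, and dense graphs are known to be Hamiltonian \cite{CHM}
(see also \cite{BDMP}). For bounded valency these results leave room for the graphs predicted by Babai.

We show that the orders of such graphs, if they exist, are about as rare as the perfect squares, or rarer.
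For all other orders the bound $cn$ can be replaced by the asymptotically best possible one, with no assumption on the
valency or on the automorphism group.

\begin{theorem}
\label{the:main}
There is a set $\E$ of positive integers with $|\E\cap[1,x]|\le x^{1/2+o(1)}$ such that every connected
vertex-transitive graph of order $n\notin\E$ contains a cycle of length $(1-o(1))n$ as $n\to\infty$.
Moreover, $\E$ contains no number of the form $kp$, where $p$ is a prime and $k<p$.
\end{theorem}

The numbers named in the last sentence already have density $\log 2$. Under a solvability assumption the error
term can be made explicit. Recall that a finite group is {\em $p$-solvable} if $p$ divides the order of none of its
nonabelian composition factors.

\begin{theorem}
\label{the:solv}
There is an absolute constant $C$ with the following property. Let $X$ be a connected graph of order $n\ge3$, and let
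$p$ be a prime such that $p\mid n$ and $p^2\nmid n$. If $X$ admits a transitive $p$-solvable group of automorphisms,
then $X$ contains a cycle of length at least $(1-Cp^{-1/100})n$.
\end{theorem}

No relation between the sizes of $p$ and $n$ is required here. For instance, groups of square-free order $n$ are
solvable, and such an $n$ has a prime divisor $p\ge\log_4n$. Hence all connected Cayley graphs of square-free order have
cycles of length $(1-o(1))n$. We stress that both theorems are asymptotic. They do not produce Hamilton paths, and so they do
not answer the question of Lov\'asz for these orders.

The closest earlier work is \cite{MZ}. From there we take the theorem for large valency, a lemma on merging cycles, and the
idea of treating graphs of slow growth separately by means of a theorem of DeVos and Mohar \cite{DM}.
The merging lemma needs long disjoint cycles covering almost all vertices, and in \cite{MZ} these come from large valency.
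We obtain them instead from a single large prime divisor of the order, using a theorem of Dobson, Gavlas, Morris and
Witte \cite{DGMW}. We then count the orders for which no prime is suitable. The count goes through composition factors, in
the spirit of Larsen's count of the genera of Hurwitz curves \cite{Lar}. It is the only part of the paper that depends on the
classification of finite simple groups, which is not needed for Theorem~\ref{the:solv}.

Section~\ref{sec:notation} fixes the notation and states the results that we quote. Ring-like graphs are
dealt with in Section~\ref{sec:ring}. In Section~\ref{sec:factor} a $2$-factor with long cycles is turned into an almost
spanning cycle. A large prime dividing the order exactly once gives rise to a normal quotient whose group is either
affine or almost simple. These two possibilities are studied in Sections~\ref{sec:affine} and~\ref{sec:simple}.
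Theorem~\ref{the:main} is assembled in Section~\ref{sec:proof}.

\section{Notation and preliminary results}
\label{sec:notation}

Graphs are simple and undirected. Apart from a covering graph in Section~\ref{sec:ring}, all graphs and groups are
finite. We write $c(X)$ for the length of a longest cycle of $X$, and $c(X)=0$ if there is no cycle.
For $A\subseteq V(X)$ we let $\partial A$ be the set of vertices outside $A$ with a neighbor in $A$.
A {\em $2$-factor} is a spanning union of disjoint cycles. If $X$ is vertex-transitive, then $\beta_r$ denotes the number
of vertices at distance at most $r$ from a given vertex.

Let $G\le\Aut X$ be transitive and let $N$ be a normal subgroup of $G$. The {\em normal quotient} $X_N$ has the orbits of $N$ as
vertices, two distinct orbits being adjacent when an edge of $X$ joins them. The group $G$ acts transitively on $X_N$. The
valency of $X_N$ is at most that of $X$, and $X_N$ is connected if $X$ is. The next two lemmas are standard.

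\begin{lemma}
\label{lem:stab}
Let $X$ be a connected graph of valency at most $d$ and let $G\le\Aut X$. Then no prime larger than $d$ divides the order
of a vertex stabilizer $G_v$.
\end{lemma}

\begin{proof}
An automorphism of prime order $p>d$ which fixes a vertex also fixes all of its neighbors. By connectedness it would be
the identity.
\end{proof}

\begin{lemma}
\label{lem:lift}
If a normal quotient $X_N$ of order $m\ge3$ has a Hamilton cycle, then $X$ has a $2$-factor in which the length of every
cycle is a multiple of $m$.
\end{lemma}

\begin{proof}
The orbits of $N$ have equal size, so the edges between two adjacent orbits form a regular bipartite graph. By K\"onig's
theorem it has a perfect matching. Choose one for each edge of the Hamilton cycle. Their union is a $2$-factor, and each
of its cycles winds around the Hamilton cycle a whole number of times.
\end{proof}

\begin{proposition}{\rm\cite{DGMW}}
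\label{pro:dgmw}
Let $X$ be a connected graph with at least three vertices, other than the Petersen graph. If $X$ admits a transitive
group of automorphisms whose commutator subgroup is trivial or cyclic of prime-power order, then $X$ has a Hamilton cycle.
\end{proposition}

We need two results of Ma and Zhao. Say that a graph $X$ has {\em property} $P(K)$ if, for every $S\subseteq V(X)$, the
components $X_1,X_2,\ldots$ of $X-S$, listed in nonincreasing order of size, satisfy
$$\sum_{j\ge2}|X_j|^{1/8}\le K|S|.$$

\begin{proposition}{\rm\cite[Theorem~1.1]{MZ}}
\label{pro:large}
There is an integer $d_0$ such that $c(X)\ge(1-d^{-1/100})n$ for every connected vertex-transitive graph $X$ of order
$n$ and valency $d\ge d_0$.
\end{proposition}

\begin{proposition}{\rm\cite[Lemma~2.3]{MZ}}
\label{pro:merge}
For every $K\ge0$ there is an $x_0$ such that the following holds for all integers $x\ge x_0$. If a graph with property $P(K)$
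contains a family of at least two disjoint cycles, each of length at least $x$ and of total length $M$, then it contains a
family of disjoint cycles, each of length at least $3x/2$ and of total length at least $(1-13x^{-1/80})M$.
\end{proposition}

A vertex-transitive graph $X$ is {\em $(s,t)$-ring-like} if $\Aut X$ has a block system $\{B_i\mid i\in\ZZ_L\}$ with blocks of
size $s$, on which it acts by rotations and reflections of $\ZZ_L$, and if every edge joins some $B_i$ to some $B_{i+e}$ with
$0\le e\le t$. The following is part of the structure theorem of DeVos and Mohar.

\begin{proposition}{\rm\cite{DM}}
\label{pro:dm}
Let $X$ be a connected vertex-transitive graph of order $n$. Let $A$ be a set of at most $n/2$ vertices such that
$A\cup\partial A$ induces a connected subgraph, and put $k=|\partial A|$. If $|A|>2k^3+k^2$ and the diameter of $X$ is at
least $31(k+1)^2$, then $X$ is $(s,t)$-ring-like for some positive integers $s,t$ with $st\le k/2$.
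\end{proposition}

\section{Ring-like graphs}
\label{sec:ring}

Throughout this section $X$ is a connected $(s,t)$-ring-like graph of order $n$ with blocks $B_i$, $i\in\ZZ_L$, and
$w=st$. We shall find a cycle missing at most $24w^5$ vertices. We may therefore assume that $n>24w^5$, so that
$L=n/s>24w^4$.

The {\em displacement} of an arc from $B_i$ to $B_{i+e}$, where $|e|\le t$, is the integer $e$. Let $\widetilde X$ be the
infinite graph whose vertices are the pairs $(v,i)$ with $i\in\ZZ$ and $v\in B_{i\bmod L}$, where $(u,i)\sim(v,j)$ if $(u,v)$ is
an arc of displacement $j-i$. We call $i$ the {\em height} of $(v,i)$, and we identify an interval of integers with the set
of vertices whose heights lie in it. The projection $\widetilde X\to X$ is a covering, and it is injective on every interval
of at most $L$ integers.

Let $G^+$ be the group of automorphisms of $X$ which rotate the blocks. It preserves displacements and has index at
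most $2$ in $\Aut X$. Thus it has at most two orbits on the blocks, and so some $g\in G^+$ maps each $B_i$ to $B_{i+2}$.
Then $\tau\colon(v,i)\mapsto(vg,i+2)$ is an automorphism of $\widetilde X$.

\begin{lemma}
\label{lem:strands}
There are a permutation $\pi$ of $V(X)$ and an integer $\delta$, $1\le\delta\le2t$, such that for every vertex $v$ the pairs
$(v,v\pi)$ and $(v\pi,v\pi^2)$ are arcs whose displacements add up to $\delta$.
\end{lemma}

\begin{proof}
Either $G^+$ is transitive on $V(X)$, or it has two orbits $V_1$ and $V_2$. In the latter case the automorphisms outside
$G^+$ interchange $V_1$ and $V_2$ and change the sign of every displacement.

\Case{1} Some arc of displacement $e>0$ has both ends in the same orbit of $G^+$. Then every orbit of $G^+$ contains such
an arc, and the images of this arc under $G^+$ form a regular digraph on that orbit. K\"onig's theorem gives a permutation
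$\pi$ such that every $(v,v\pi)$ is an arc of displacement $e$. Take $\delta=2e$.

\Case{2} There is no such arc. As $X$ is connected, $G^+$ has two orbits, and arcs inside an orbit have displacement $0$. If
all arcs from $V_1$ to $V_2$ had the same displacement, a component of $X$ would lie in the union of two blocks.
So two displacements $e>e'$ occur among these arcs. The arcs from $V_1$ to $V_2$ with either displacement form a regular
bipartite graph. Choose a perfect matching in each of the two. Let $\pi$ follow the first matching from $V_1$ to $V_2$ and
the second from $V_2$ to $V_1$, and take $\delta=e-e'$.
\end{proof}

Since $0<\delta<L$, the permutation $\pi^2$ has no fixed point. So the cycles of $\pi$ form a $2$-factor $F$ of $X$.
It lifts to a partition of $\widetilde X$ into two-way infinite paths, which we call {\em strands}. Along a strand the height
changes by at most $t$ in each step and increases by $\delta$ in every two steps. This has two consequences.
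\begin{itemize}
\item[(S1)] Every strand meets every interval of $t$ integers. In particular there are at most $w$ strands.
\item[(S2)] A subpath of a strand with both ends in $[a,b]$ lies in $[a-t,b+t]$.
\end{itemize}

\begin{lemma}
\label{lem:local}
Let $a$ be even. If two vertices of $[a,a+t)$ are in the same component of $\widetilde X$, then they are joined by a path
inside $[a-2w,a+t+2w)$.
\end{lemma}

\begin{proof}
Applying a power of $\tau$, we may assume that $a=0$. Put $\Sigma=[0,t)$ and $\Sigma'=[0,t+2)$. For $j\ge0$ let $R_j$ be the
equivalence relation on $\Sigma$ of being joined by a path inside $[0,t+2j)$. Clearly $R_j\subseteq R_{j+1}$.

Take a path inside $[0,t+2j+2)$ with ends in $\Sigma$, and cut it at all of its vertices in $\Sigma'$. A piece which is not a
single edge has all of its inner vertices at heights at least $t+2$. Its ends therefore lie in $[2,t+2)=\Sigma\tau$, and they are related
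by the image $R_j\tau$ of $R_j$. It follows that $R_{j+1}$ is the restriction to $\Sigma$ of the equivalence relation on
$\Sigma'$ generated by $R_j\tau$ and the edges inside $\Sigma'$. This rule does not depend on $j$. Hence the
sequence $(R_j)$ is constant as soon as two consecutive terms agree. Since $\Sigma$ has $w$ vertices, $R_j=R_w$ for all $j\ge w$.

Thus a path inside $[0,\infty)$ with ends in $\Sigma$ can be replaced by one inside $[0,t+2w)$. The same argument with
$\tau^{-1}$ replaces a path inside $(-\infty,t)$ by one inside $[-2w,t)$. No edge jumps over $\Sigma$, so every path with ends
in $\Sigma$ is a concatenation of paths of these two kinds.
\end{proof}

\begin{proposition}
\label{pro:ring}
A connected $(s,t)$-ring-like graph $X$ of order $n$ satisfies $c(X)\ge n-24(st)^5$.
\end{proposition}

\begin{proof}
Fix a component $\widetilde X_0$ of $\widetilde X$. It projects onto $X$, so every cycle of $F$ is the image of a strand in
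$\widetilde X_0$. By (S1), $F$ has at most $w$ cycles.

Call the intervals $[6wi,6w(i+1))$ {\em windows}. Let $I_1,\ldots,I_w$ be consecutive disjoint intervals, each consisting of
$w^2+3$ windows. Together they contain $6w^2(w^2+3)\le24w^4<L$ integers. So their union projects injectively to a set of at
most $24w^5$ vertices of $X$.

We merge the cycles of $F$ two at a time, using $I_j$ in step $j$. After $j$ steps we shall have a partition of the cycles of
$F$ into classes and a family of disjoint cycles of $X$, one for each class, with the following property. Every path of
$F$ (possibly a single vertex) which avoids the image of $I_1\cup\cdots\cup I_j$ lies on the cycle belonging to its class. For
$j=0$ take the cycles of $F$, each in a class of its own.

Suppose that at least two classes remain after $j-1$ steps. Color each strand of $\widetilde X_0$ with the class of its image.
By (S1) and Lemma~\ref{lem:local}, applied with $a=6wi+2w$, every window contains a path of $\widetilde X_0$ between strands of
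different colors. Hence it contains an edge between strands of different colors. Choose such an edge in every window of $I_j$
except the first and the last. Of these $w^2+1$ edges, two join the same pair of strands. Call them $uv$ and $u'v'$, where
$u,u'$ lie on one strand and $v,v'$ on the other.

By (S2), the subpaths of these strands from $u$ to $u'$ and from $v$ to $v'$ lie in $I_j$. So they project to subpaths of two
different cycles of our family. Delete the edges and inner vertices of these two subpaths, and add the images of $uv$ and
$u'v'$. The two cycles become one. We unite their classes, and the required property is preserved.

After fewer than $w$ steps a single cycle remains. It contains all vertices outside the image of $I_1\cup\cdots\cup I_w$.
\end{proof}

\section{Graphs having a $2$-factor with long cycles}
\label{sec:factor}

Throughout this section $X$ is a connected vertex-transitive graph of order $n$. As in \cite{MZ}, we distinguish two cases
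according to the growth of balls. Fix an integer $r_0$ such that
$$r\ge31(k+1)^2\quad\mbox{and}\quad r/2\ge2k^3+k^2\qquad\mbox{whenever } r\ge r_0 \mbox{ and } 0\le k\le2r^{1/6}.$$
We say that $X$ {\em grows slowly} if $\beta_r\le n/2$ and $\beta_r<r^{7/6}$ for some integer $r\ge r_0$.

\begin{lemma}
\label{lem:slow}
If $X$ grows slowly, then $c(X)\ge n-24n^{5/6}$.
\end{lemma}

\begin{proof}
Take $r$ as in the definition and fix a vertex $v$. Since $\beta_r<n$, the diameter of $X$ exceeds $r$. For some integer $j$ with
$r/2<j\le r$, the number $k$ of vertices at distance exactly $j$ from $v$ is at most $2r^{1/6}$. Let $A$ be the ball of radius
$j-1$ about $v$. Then $|\partial A|=k$ and $r/2<j\le|A|\le n/2$. By Proposition~\ref{pro:dm}, $X$ is $(s,t)$-ring-like with
$st\le r^{1/6}\le n^{1/6}$. Now apply Proposition~\ref{pro:ring}.
\end{proof}

\begin{lemma}
\label{lem:fast}
There is an absolute constant $K$ such that $X$ has property $P(K)$ unless it grows slowly.
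\end{lemma}

\begin{proof}
Let $S\subseteq V(X)$. For an integer $r\ge0$ let $U_r$ be the union of those components of $X-S$ which have at most
$\beta_r/2$ vertices. We first show that
\begin{equation}
\label{eq:sep}
|U_r|\le2(r+1)|S|.
\end{equation}
Choose, each time uniformly at random, a vertex $u$, a vertex $v$ at distance at most $r$ from $u$, and a shortest path from $u$
to $v$. The distribution of this path is invariant under $\Aut X$. So all vertices lie on it with the same probability, which is
at most $(r+1)/n$. The path thus meets $S$ with probability at most $(r+1)|S|/n$. On the other hand, if $u\in U_r$, then
with probability at least $1/2$ the vertex $v$ is outside the component of $u$, and then the path meets $S$. This
proves (\ref{eq:sep}).

Now suppose that $X$ does not grow slowly. Given $i\ge0$, put $\rho=\max\{r_0,\lceil2^{6(i+1)/7}\rceil\}$. Either
$\beta_\rho\ge\rho^{7/6}\ge2^{i+1}$, or $\beta_\rho>n/2$. In the latter case any two balls of radius $\rho$ meet, and so
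$\beta_{2\rho}=n$. In both cases $\beta_{2\rho}/2\ge\min\{2^i,n/2\}$.

Let $X_1,X_2,\ldots$ be the components of $X-S$ in nonincreasing order of size. For $j\ge2$ we have $|X_j|\le n/2$.
So those $X_j$ with $j\ge2$ and $2^{i-1}<|X_j|\le2^i$ lie in $U_{2\rho}$. By (\ref{eq:sep}) their total size is at most
$C_02^{6i/7}|S|$, where $C_0$ is an absolute constant. Each of them satisfies $|X_j|^{1/8}\le2\cdot2^{-7i/8}|X_j|$. Therefore
$$\sum_{j\ge2}|X_j|^{1/8}\le2C_0|S|\sum_{i\ge0}2^{-i/56},$$
and the last series converges.
\end{proof}

\begin{proposition}
\label{pro:factor}
There is an absolute constant $C_1$ with the following property. If a connected vertex-transitive graph $X$ of order $n$
has a $2$-factor all of whose cycles have length at least $x$, where $x$ is a positive integer, then
$c(X)\ge(1-C_1x^{-1/80})n$.
\end{proposition}

\begin{proof}
If $X$ grows slowly, use Lemma~\ref{lem:slow} and the fact that $x\le n$. Otherwise $X$ has property $P(K)$ with $K$ as in
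Lemma~\ref{lem:fast}. Let $x_0$ be given by Proposition~\ref{pro:merge}. Taking $C_1\ge x_0^{1/80}$, we may assume that $x\ge x_0$.

Starting with the given $2$-factor, apply Proposition~\ref{pro:merge} as long as at least two cycles are present. After $i$
applications all cycles have length at least $\lceil(3/2)^ix\rceil$, so the process stops. The total length has then decreased by at most
$$13nx^{-1/80}\sum_{i\ge0}(2/3)^{i/80},$$
and at most one cycle is left.
\end{proof}

\section{Graphs with an affine quotient}
\label{sec:affine}

The following lemma describes the normal quotient attached to a large prime.

\begin{lemma}
\label{lem:quotient}
Let $X$ be a connected graph of order $n$ and let $G\le\Aut X$ be transitive. Let $p$ be a prime larger than the valency of
$X$ such that $p\mid n$ and $p^2\nmid n$. Let $N$ be the largest normal subgroup of $G$ of order prime to $p$, and put $H=G/N$.
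Then $p$ divides the order of $X_N$, the group $H$ acts faithfully on $X_N$, and one of the following holds:
\begin{itemize}
\item[(i)] $H$ has a normal subgroup $T$ of order $p$ such that $H/T$ is abelian;
\item[(ii)] $H$ has a nonabelian simple normal subgroup $T$ of order divisible by $p$.
\end{itemize}
\end{lemma}

\begin{proof}
We have $|G|=n|G_v|$, so by Lemma~\ref{lem:stab} the prime $p$ divides $|G|$ exactly once. The orbits of $N$ have size prime to $p$,
and hence $p$ divides their number. The kernel of the action of $G$ on $X_N$ thus has index divisible by $p$. So its
order is prime to $p$, and it equals $N$.

Let $T$ be a minimal normal subgroup of $H$. It is a direct product of isomorphic simple groups, and $p$ divides $|T|$ by the
choice of $N$. As $p^2\nmid|H|$, the group $T$ is simple. If it is nonabelian, then (ii) holds. Otherwise $|T|=p$, and $T$ is a
central Sylow $p$-subgroup of its centralizer $C_H(T)$. By Burnside's transfer theorem $C_H(T)$ has a normal $p$-complement.
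This complement is normal in $H$, and therefore trivial. So $C_H(T)=T$, and $H/T$ embeds in the abelian group $\Aut T$.
\end{proof}

We call the quotient $X_N$ {\em affine} in case (i) and {\em almost simple} in case (ii).

\begin{proposition}
\label{pro:affine}
In the situation of Lemma~\ref{lem:quotient}, suppose that $p\ge7$ and that $X_N$ is affine. Then
$c(X)\ge(1-C_1p^{-1/80})n$.
\end{proposition}

\begin{proof}
The commutator subgroup of $H$ has order $1$ or $p$. The order of $X_N$ is divisible by $p\ge7$, so $X_N$ is not the Petersen
graph. By Proposition~\ref{pro:dgmw} it has a Hamilton cycle. By Lemma~\ref{lem:lift}, $X$ has a $2$-factor all of whose
cycles have length at least $p$, and Proposition~\ref{pro:factor} applies.
\end{proof}

\noindent{\sc Proof of Theorem~\ref{the:solv}:}
Put $p_0=\max\{d_0,7\}$ and $C=\max\{C_1,p_0^{1/100}\}$. The assertion is trivial for $p<p_0$, so let $p\ge p_0$. If the valency
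of $X$ is at least $p$, apply Proposition~\ref{pro:large}. If it is smaller, apply Lemma~\ref{lem:quotient} to the given
$p$-solvable group. Case (ii) cannot occur, and Proposition~\ref{pro:affine} gives the result.\hfill$\Qed$

\section{Graphs with an almost simple quotient}
\label{sec:simple}

We do not look for cycles in these graphs. We show instead that, for bounded valency, an almost simple quotient
severely restricts the order. Throughout this section an integer $d\ge3$ is fixed, and constants may depend on it. A positive integer is
{\em smooth} if it has no prime divisor larger than $d$. We write $m^*$ for the quotient of $m$ by its largest smooth divisor.
Note that
\begin{equation}
\label{eq:smooth}
\sum_{a\ \mathrm{smooth}}a^{-\sigma}=\prod_{p\le d}(1-p^{-\sigma})^{-1}<\infty\qquad\mbox{for every }\sigma>0.
\end{equation}

\begin{lemma}
\label{lem:orders}
Let $T$ run through the nonabelian finite simple groups, up to isomorphism.
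\begin{itemize}
\item[(i)] The series $\sum_T(|T|^*)^{-\sigma}$ converges for every $\sigma>1/2$.
\item[(ii)] Apart from the groups $\PSL(2,q)$ and finitely many others, $|T|^*>p^2$ for every prime divisor $p$ of $|T|$.
\end{itemize}
\end{lemma}

\begin{proof}
We use the classification of finite simple groups. The sporadic groups and the Tits group may be ignored. Every prime has
exponent at most $m$ in $m!$, so $|A_m|^*\ge m!/D^m$ for a constant $D$. This settles both assertions for the alternating groups.

Let $T$ be of Lie type in characteristic $r$. Let $\ell$ be the rank and $\nu$ the number of positive roots of the
underlying algebraic group, so that $\nu\ge\ell(\ell+1)/2$. Let $q$ be the usual parameter. It is a power of $r$, except for the
Suzuki and Ree groups, where $q^2$ is a power of $r\in\{2,3\}$. Boundedly many groups share a pair $(\ell,q)$, and $\ell=1$ gives
$\PSL(2,q)$. The order formulas (see \cite[Section~24]{MT}) show that
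$$|T|=z^{-1}q^\nu f_1\cdots f_j,\qquad j\le\ell,\qquad z\le\ell+1,\qquad f_1\cdots f_j\ge2^{-\ell}q^{\nu+\ell},$$
where $z$ is prime to $r$ and each $f_i$ is a positive integer dividing a number $r^a-1$ with $1<r^a\le q^{6\ell}$. Furthermore, every
prime $p\ne r$ dividing $|T|$ divides the order of a maximal torus, and so $p\le(q+1)^\ell$ (see \cite[Sections~25 and~26]{MT}).

\Case{1} $r>d$ and $\ell\ge2$. Then $q\ge5$ is an integer and $q^\nu$ divides $|T|^*$. The contribution to the series
in (i) is at most a constant times
$$\sum_{q\ge5}\ \sum_{\ell\ge2}q^{-\sigma\ell(\ell+1)/2},$$
which is finite because $3\sigma>1$. As for (ii), if $p\le r$, then $|T|^*\ge q^3>p^2$. If $p>r$, then $|T|^*\ge q^\nu p$, and
$q^\nu\ge q^{3\ell/2}>(q+1)^\ell\ge p$.

\Case{2} $r>d$ and $\ell=1$. Only (i) is in question. Write $q+1=ab$ with $a$ smooth and $b=(q+1)^*$. Since $|T|=q(q^2-1)/2$,
we have $|T|^*\ge qb\ge ab^2/2$. The pair $(a,b)$ determines $q$, so the contribution to the series is at most
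$$2^\sigma\sum_{a\ \mathrm{smooth}}a^{-\sigma}\sum_{b\ge1}b^{-2\sigma}.$$
This is finite by (\ref{eq:smooth}).

\Case{3} $r\le d$. Let $p\le d$ be a prime other than $r$, and let $v_p$ be the $p$-adic valuation. The number $y=r^{2(p-1)}$ is
congruent to $1$ modulo $p$, and modulo $4$ if $p=2$. Hence, for every $a\ge1$,
$$v_p(r^a-1)\le v_p(y^a-1)=v_p(y-1)+v_p(a).$$
So the largest smooth divisor of $r^a-1$ is at most $Da$ for a constant $D\ge1$. It follows that
$$|T|^*\ge\frac{f_1^*\cdots f_j^*}{z}\ge\frac{q^{\nu+\ell}}{(\ell+1)(12D\ell\log_2q)^\ell}=q^{(1-o(1))(\nu+\ell)}$$
as $|T|\to\infty$. Here we used that $\nu\ge\ell^2/2$ and that $\ell\log q\to\infty$.

In particular $|T|^*\ge q^\ell$ with finitely many exceptions. Since $q=r^{b/2}$ for a positive integer $b$, and
$\sum_{r\le d}\sum_{b,\ell\ge1}r^{-\sigma b\ell/2}$ converges, we obtain (i). For (ii) let $\ell\ge2$. Then
$$\frac{\log|T|^*}{\log\big((q+1)^{2\ell}\big)}\ge(1-o(1))\,\frac{(\ell+3)\log q}{4\log(q+1)}.$$
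As $|T|\to\infty$ we have $\max\{\ell,q\}\to\infty$, while $q\ge\sqrt2$. So the lower limit of the right-hand side is at least $5/4$.
Thus, with finitely many exceptions, $|T|^*$ exceeds both $(q+1)^{2\ell}$ and $r^2$.
\end{proof}

The groups left out of Lemma~\ref{lem:orders}(ii) are handled by looking at their subgroups.

\begin{lemma}
\label{lem:psl}
Let $Y$ be a connected graph of valency at most $d$, and let $H\le\Aut Y$ be transitive with a simple normal subgroup
$T\cong\PSL(2,q)$. Then $|T_v|\le\max\{60,2\cdot d!\}$ for every vertex $v$.
\end{lemma}

\begin{proof}
Suppose not, and let $r$ be the prime dividing $q$. The stabilizers $T_v$ are conjugate in $H$, and they are proper
subgroups of $T$ because $T$ acts faithfully. If $u\sim v$, then $T_u\cap T_v$ has index at most $d$ in $T_v$.
We shall attach to each $T_v$, in a way compatible with conjugation in $T$, a nontrivial proper subgroup $Q_v$ of $T$ such that
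$Q_u=Q_v$ whenever $u\sim v$. As $Y$ is connected, all the $Q_v$ then coincide, and so they are normal in $T$. This is a contradiction.

Recall that the Sylow $r$-subgroups of $T$, together with its cyclic subgroups of orders $(q\pm1)/\gcd(2,q-1)$, partition the
nonidentity elements of $T$ \cite[II.8.5]{Hup}. By Dickson's list of subgroups \cite[II.8.27]{Hup}, one of the following cases
holds for all the stabilizers simultaneously. Let $u\sim v$.

\Case{1} $T_v$ has a nontrivial normal Sylow $r$-subgroup $A_v$ whose index divides $|A_v|-1$. Since $|T_v|>d^2$, we have $|A_v|>d$.
So $A_v\cap T_u$ is a nontrivial $r$-group, and it lies in $A_u$. Let $Q_v$ be the member of the partition which
contains $A_v$. Then $Q_u\cap Q_v\ne1$, and so $Q_u=Q_v$.

\Case{2} $T_v$ is cyclic or dihedral, and its largest cyclic subgroup $A_v$ has order prime to $r$. Since $|T_v|>4d$, the
cyclic group $A_v\cap T_u$ has order greater than $2$, and so it lies in $A_u$. Define $Q_v$ as in Case~1.

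\Case{3} $T_v$ is isomorphic to $\PSL(2,q_0)$ or $\PGL(2,q_0)$. Let $Q_v$ be its commutator subgroup. It is simple of order greater
than $d!$, so it has no proper subgroup of index at most $d$. Hence $Q_v\le T_u$. Being perfect, $Q_v$ lies in $Q_u$, and so the two
are equal.
\end{proof}

\section{The proof of the main theorem}
\label{sec:proof}

For $\eps>0$ let $\E(\eps)$ be the set of integers $n\ge3$ for which some connected vertex-transitive graph $X$ of order $n$
has $c(X)<(1-\eps)n$.

\begin{proposition}
\label{pro:count}
For every $\eps>0$ and $\sigma>1/2$ the series $\sum_{n\in\E(\eps)}n^{-\sigma}$ converges. Moreover, $\E(\eps)$ contains only
finitely many numbers $kp$ with $k<p$.
\end{proposition}

\begin{proof}
Fix an integer $d\ge\max\{d_0,7\}$ with $d^{-1/100}\le\eps$ and $C_1d^{-1/80}\le\eps$, and use the notation of
Section~\ref{sec:simple}. Let $n\in\E(\eps)$, let $X$ be a corresponding graph, and put $G=\Aut X$. By Proposition~\ref{pro:large} the
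valency of $X$ is less than $d$. By Lemma~\ref{lem:stab} it follows that
\begin{equation}
\label{eq:star}
|G|^*=n^*.
\end{equation}
Lemma~\ref{lem:quotient} and Proposition~\ref{pro:affine} give the following.
\begin{itemize}
\item[$(\dagger)$] If a prime $p>d$ divides $n$ exactly once, then the quotient of $X$ attached to $p$ is almost simple. In particular
$p$ divides the order of a nonabelian composition factor of $G$.
\end{itemize}

Let $b$ be the product of the numbers $|T|^*$ over all nonabelian composition factors $T$ of $G$, counted with multiplicity. By
(\ref{eq:star}), $b$ divides $n^*$. By $(\dagger)$, a prime which divides $n^*/b$ exactly once must divide $b$. A number in which
every prime divisor occurs at least twice is the product of a square and a cube. Therefore
$$n=a\,b\,b'e^2f^3,$$
where $a$ is smooth, $b'$ divides $b$, and $e,f$ are positive integers.

Let $\mathcal B$ be the set of all finite products of numbers $|T|^*$ with $T$ nonabelian simple, including the empty product.
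Choose $\sigma'$ with $1/2<\sigma'<\sigma$. The number of divisors of $b$ is at most $D b^{\sigma-\sigma'}$ for a constant $D$, and so
$$\sum_{n\in\E(\eps)}n^{-\sigma}\le D\,\zeta(2\sigma)\,\zeta(3\sigma)\sum_{a\ \mathrm{smooth}}a^{-\sigma}\ \sum_{b\in\mathcal B}b^{-\sigma'}.$$
The sum over $a$ is finite by (\ref{eq:smooth}). By Lemma~\ref{lem:orders}(i), we also have
$$\sum_{b\in\mathcal B}b^{-\sigma'}\le\prod_{T:\ |T|^*>1}\big(1-(|T|^*)^{-\sigma'}\big)^{-1}<\infty.$$
This proves the first assertion.

Now suppose that $n=kp$ with $k<p$ and $p>d$. By $(\dagger)$ we are in case (ii) of Lemma~\ref{lem:quotient}. Let $X_N$ and $T$ be
as there. By (\ref{eq:star}) we have $|T|^*\le n<p^2$. Since $p$ divides $|T|$, Lemma~\ref{lem:orders}(ii) shows that either $p$ is bounded
in terms of $d$, or $T\cong\PSL(2,q)$. In the latter case $q\ge p-1$. Applying Lemma~\ref{lem:psl} to $X_N$, we get
$$p^2>n\ge|V(X_N)|\ge\frac{|T|}{|T_v|}\ge\frac{p(p-1)(p-2)}{4\cdot d!}.$$
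So $p$ is again bounded in terms of $d$, and hence so is $n$.
\end{proof}

\noindent{\sc Proof of Theorem~\ref{the:main}:}
For every $\sigma>0$ we have $|\E(\eps)\cap[1,x]|\le x^\sigma\sum_{n\in\E(\eps)}n^{-\sigma}$. By Proposition~\ref{pro:count} we can
therefore choose integers $3\le x_1<x_2<\cdots$ such that, for each $j$,
$$|\E(1/j)\cap[1,x]|\le x^{1/2+1/j}\qquad\mbox{for all }x\ge x_j,$$
and $\E(1/j)$ contains no number $kp\ge x_j$ with $k<p$. Put
$$\E=\bigcup_{j\ge1}\big(\E(1/j)\cap[x_j,\infty)\big).$$
Then $\E$ contains no number $kp$ with $k<p$. The sets $\E(1/j)$ increase with $j$. So for $x_j\le x<x_{j+1}$ the set $\E\cap[1,x]$
lies in $\E(1/j)$, and it has at most $x^{1/2+1/j}$ members. Finally, if $n\notin\E$ and $n\ge x_j$, then $n\notin\E(1/j)$. This means that
every connected vertex-transitive graph of order $n$ contains a cycle of length at least $(1-1/j)n$.\hfill$\Qed$

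\end{document}
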